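\documentclass[12pt]{article}
\usepackage{a4}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\bF}{\mathbf{F}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\ord}{ord}

\title{Near-optimal incidence and Beck-type bounds over all fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine, up to a factor $N^{\epsilon}$, the maximum number of incidences between $m\leq N$ points and $n\leq N$ lines over any given field $F$. It is the Szemer\'edi-Trotter bound plus an explicit term that depends only on the finite subfields of $F$. The result is sharp up to a constant if the characteristic is at least $N^{\epsilon}$, and so in particular over $\mathbb{F}_{p^d}$ for each fixed $d$. Over $\mathbb{F}_{2^d}$ with $d$ prime it gives $O_{\epsilon}(N^{4/3+\epsilon}+N^2/2^d)$ incidences. In positive characteristic, sharp exponents were previously known for prime fields and algebraically closed fields.

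We deduce that if $P\subseteq F^2$, and $F$ has no subfield with order in $(q,|P|]$, then either a positive proportion of $P$ is collinear or $P$ determines $\Omega_{\epsilon}(|P|^2/(q+|P|^{\epsilon})^2)$ lines.
\end{abstract}

\section{Introduction}

This paper asks how much of the theorems of Szemer\'edi-Trotter and Beck survives over a field $F$ of characteristic $p>0$. We show that, apart from an arbitrarily small power, the only loss is the one caused by finite subfields of $F$.

We write $X\ll Y$, $X=O(Y)$ or $Y=\Omega(X)$ if $X\leq CY$ for a constant $C$. A subscript records a parameter on which $C$ may depend. The constants in our theorems never depend on the field.

\subsection{Incidence bounds over an arbitrary field}

Let $I(P,L)$ be the number of incidences between a set $P$ of $m$ points and a set $L$ of $n$ lines in $F^2$, and put $N=\max\{m,n\}$. The trivial bound is $O(N^{3/2})$. Szemer\'edi and Trotter \cite{ST} proved the sharp bound $O((mn)^{2/3}+m+n)$ over $\mathbb{R}$. T\'oth \cite{toth} proved it over $\mathbb{C}$, and hence in characteristic zero.

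Over $\mathbb{F}_p$ the first power saving is due to Bourgain, Katz and Tao \cite{BKT}. For $N<p$ it was made explicit by Helfgott and Rudnev \cite{HR}. Jones \cite{jones} reached the exponent $\frac32-\frac1{662}+o(1)$, and Stevens and de Zeeuw \cite{SdZ} reached $\frac{22}{15}$. Recently Lewko \cite{lewko} and, independently, Miao and Xie \cite{MX} settled the prime field case by proving
\begin{equation}\label{eq:lewko}
I(P,L)\ll (mn)^{2/3}+m+n+\frac{mn}{p}.
\end{equation}
This holds in every field of characteristic $p$. Yu \cite{yu} then showed that if $m\leq n$ and $p^{2j-2}\leq n<p^{2j}$, the last term can be replaced by $p^{j-1}m+mn/p^j$, and that this is sharp for algebraically closed fields.

These bounds see only the characteristic of $F$, so for bounded $p$ they cannot improve on the exponent $3/2$. Bounds that see more of the field have been much weaker. Vinh \cite{vinh} proved $I(P,L)\leq mn/|F|+\sqrt{|F|mn}$ for finite $F$, which is effective for large sets. Jones \cite{jonesq} obtained a small power saving for sets that avoid subfields in a suitable sense. Bays and Martin \cite{BM} discuss the expectation that large finite subfields are the only obstruction, and obtain a power saving over function fields. Over $\mathbb{F}_q(t)$, Tartarotti \cite{tart} recently proved the bound $O_q(m^{8/9}n^{5/9}+m+n)$.

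We find the correct exponent for every field. Define
$$\Sigma_F(m,n)=\max_{q,\alpha,\beta}\ \min\left\{q^{\beta}m,\ q^{\alpha}n,\ \frac{mn}{q^{\alpha+\beta-1}}\right\},$$
where $q$ runs over the orders of the finite subfields of $F$, and $\alpha,\beta$ run over the positive integers.

\begin{theorem}\label{theorem:incidences}
Let $\epsilon>0$ and let $F$ be a field of characteristic $p>0$. If $P$ is a set of $m$ points and $L$ a set of $n$ lines in $F^2$, and $N=\max\{m,n\}$, then
$$I(P,L)\ll_{\epsilon} N^{\epsilon}(mn)^{2/3}+m+n+\Sigma_F(m,n).$$
If $p\geq N^{\epsilon}$ then the factor $N^{\epsilon}$ can be omitted.

Conversely, if $m^{1/2}\leq n\leq m^2$ and $N\leq|F|^2$, then some $m$ points and $n$ lines in $F^2$ have $\Omega\left((mn)^{2/3}+m+n+\Sigma_F(m,n)\right)$ incidences.
\end{theorem}

Outside the range $m^{1/2}\leq n\leq m^2$, Cauchy-Schwarz already gives $O(m+n)$. The three quantities in the definition of $\Sigma_F$ have geometric mean $q^{1/3}(mn)^{2/3}$. So if $F$ has no subfield of order strictly between $q_1$ and $q_2$ then
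\begin{equation}\label{eq:simple}
\Sigma_F(m,n)\leq q_1^{1/3}(mn)^{2/3}+\frac{mn}{q_2}.
\end{equation}
Here are three special cases.
\begin{enumerate}
\item Over $\mathbb{F}_{p^d}$ the maximum number of incidences is determined up to a constant depending only on $d$. For example, $N=p^4$ points and lines over $\mathbb{F}_{p^3}$ have $O(N^{4/3})$ incidences. The bounds of Yu and Vinh give $N^{3/2}$ and $N^{11/8}$.
\item Over $\mathbb{F}_{2^d}$ with $d$ prime, $I(P,L)\ll_{\epsilon}N^{4/3+\epsilon}+N^2/2^d$.
\item If $F$ has a largest finite subfield $\mathbb{F}_q$ then $I(P,L)\ll_{\epsilon}(N^{\epsilon}+q^{1/3})N^{4/3}$. Over $\mathbb{F}_q(t)$ this lowers the exponent $13/9$ to $4/3+\epsilon$.
\end{enumerate}
We expect that the factor $N^{\epsilon}$ is never needed, but we have not proved this. The proof uses an ultraproduct and gives no explicit constants.

\subsection{Beck-type theorems over an arbitrary field}

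Let $L(P)$ be the set of lines containing at least two points of $P$. Beck's theorem \cite{beck} says that a finite $P\subseteq\mathbb{R}^2$ has either $\Omega(|P|)$ collinear points or $|L(P)|\gg|P|^2$. For $P\subseteq\mathbb{F}_p^2$ with $|P|<p$, Jones \cite{jones} proved a version with exponent $1+\frac1{109}-o(1)$, and the exponent $2$ now follows from (\ref{eq:lewko}). We remove the restriction on $|P|$.

\begin{theorem}\label{theorem:beck}
Let $\epsilon>0$ and $q\geq1$. If $P\subseteq F^2$ is finite and $F$ has no subfield with order in $(q,|P|]$, then one of the following holds:
\begin{enumerate}
\item Some line contains $\Omega_{\epsilon}(|P|)$ points of $P$.
\item $|L(P)|\gg_{\epsilon}|P|^2/(q+|P|^{\epsilon})^2$.
\end{enumerate}
\end{theorem}

The dependence on $q$ is best possible. If $V\subseteq F$ is a finite nonzero $\mathbb{F}_q$-subspace then $P=\mathbb{F}_q\times V$ has at most $|P|/q$ collinear points and determines $|P|^2/q^2+q$ lines.

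\subsection{Structure of the paper}

An incidence $y=ax+b$ in a subplane $\mathbb{F}_q^2$ also satisfies the twisted relation $y^q=ax^q+b$. Section \ref{section:relation} shows that any configuration with too many incidences satisfies some relation of this kind. That section combines the interpolation of Miao and Xie with Lewko's multiplicity count. The idea of carrying these arguments past degree $p$ by higher derivatives is already in \cite{yu}.

The new work is to extract a subfield of $F$ from the relation. Section \ref{section:refine} rewrites the relation in terms of boundedly many Frobenius powers of the coordinates, and Section \ref{section:linear} derives from it relations of bounded degree. Section \ref{section:period} shows that the Frobenius exponents involved lie in an arithmetic progression. It is modelled on the linear analogues of Kneser's theorem \cite{HLX,MZ,LP}. Section \ref{section:subfield} locates the subfield, using an idea from the work of Pillay and Ziegler \cite{PZ} on jet spaces over difference fields. Section \ref{section:proofs} deduces the two theorems. None of the results cited so far is needed as an input.

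\section{Finding a twisted relation}\label{section:relation}

Until Section \ref{section:proofs} we assume that $F$ is infinite and perfect, and that no line of $L$ is vertical. This costs nothing: the perfect closure of a rational function field over $F$ has the same finite subfields as $F$, and over it we can change coordinates. An incidence is then a quadruple $(x,y,a,b)$ with $y=ax+b$. Write $I=I(P,L)$ and
$$r=\frac Im,\qquad k=\frac In,\qquad E=\frac{I^3}{(mn)^2},\qquad \Delta=\frac{mn}{I}=\frac{rk}{E}.$$
Thus $r$ and $k$ are the average degrees, and $E$ measures the excess over the Szemer\'edi-Trotter bound.

\begin{proposition}\label{theorem:relation}
Suppose that $r\geq2$ and $E\geq800$. Then there exist a power $Q\geq r/20$ of $p$ and a nonzero $H_0\in F[X,Y,A,B]$ with
$$\deg_{X,Y}H_0\leq 10\Delta/Q,\qquad \deg_{A,B}H_0\leq 20r/E,$$
such that $H_0(x^Q,y^Q,a,b)=0$ for at least $I/4$ incidences.
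\end{proposition}

\begin{proof}
Cauchy-Schwarz gives $I^2\leq m(n^2+I)$, so $m/k^2=r/E\geq1/2$. Let $s=\lceil16r/E\rceil\leq20r/E$, and let $d$ be the largest integer less than $sk/2$. Then $d\leq10\Delta$.

Consider $f\in F[X,Y,A]$ with $\deg_{X,Y}f\leq d$ and $\deg_Af\leq s$. The coefficient of $U^j$ in $f(x+U,y+AU,A)$ has degree at most $s+j$ in $A$. So requiring $U^s$ to divide this expression for all $(x,y)\in P$ imposes at most $2s^2m$ linear conditions. There are more than $s^3k^2/8\geq2s^2m$ unknowns, so a nonzero solution $f$ exists. If a line $y=ax+b$ contains at least $k/2$ points of $P$ then $f(X,aX+b,a)$ has more than $d$ roots with multiplicity, and so is zero. We say that $f$ \emph{contains} the line. Such lines of $L$ carry at least $I/2$ incidences, and each is contained in an irreducible factor of $f$.

Put $B=Y-AX$, so that $F[X,Y,A]=F[X,A,B]$. For $q=1,p,p^2,\dots$ let $f_q$ be the product of the distinct irreducible factors of $f$ that lie in $F[X^q,A,B]$ but not in $F[X^{pq},A,B]$. Let $d_q$ and $s_q$ be its degrees in $(X,Y)$ and in $A$, in the original variables, and let $L_q$ be the set of lines of $L$ that it contains. Let $g_q$ be the derivative of $f_q$ with respect to $X^q$, with $A,B$ held fixed. Every irreducible factor of $f_q$ has nonzero derivative, so $f_q$ and $g_q$ are coprime. By Gauss's lemma they remain so in $F(A)[X,Y]$.

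Suppose that $(x,y)$ lies on $\rho$ lines of $L_q$. The coefficient of $U^j$ in $f_q(x+U,y+AU,A)$ vanishes at $\rho$ slopes, so it is zero for $j<\rho-s_q$. Differentiating with respect to $U^q$ shows that $g_q(x+U,y+AU,A)$ has order at least $\rho-s_q-q$ in $U$. Hence the plane curves $f_q=0$ and $g_q=0$ over $F(A)$ have intersection multiplicity at least $\rho-s_q-q$ at $(x,y)$. B\'ezout's theorem gives $I(P,L_q)\leq m(s_q+q)+d_q^2$, and so
$$\sum_{q<r/20}I(P,L_q)\leq ms+\frac{mr}{10}+d^2\leq\frac I{10}+\frac{120I}{E}\leq\frac I4.$$

Let $Q$ be the least power of $p$ with $Q\geq r/20$. The product of the remaining irreducible factors of $f$ lies in $F[X^Q,A,B]$, and it contains lines carrying at least $I/4$ incidences. Since $B^Q=Y^Q-A^QX^Q$, we can write it as
$$\sum_{0\leq j<Q}h_j(X^Q,Y^Q,A)(Y-AX)^j.$$
The monomials of the $j$th term have $(X,Y)$-degree congruent to $j$ modulo $Q$, so different terms do not cancel. Therefore $\deg_Ah_j+j\leq s$ and $Q\deg_{X,Y}h_j\leq d$ whenever $h_j\neq0$. Take $H_0=\sum_jh_j(X,Y,A)B^j$, with $B$ now an independent variable.
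\end{proof}

\section{Refining the relation}\label{section:refine}

This section replaces $H_0$ by a polynomial in several Frobenius powers of the coordinates, which has nonzero gradient in each of them.

Fix $0<\epsilon\leq1$. In Sections \ref{section:refine} to \ref{section:subfield} we consider a sequence of triples $(F,P,L)$, indexed by a suppressed parameter $\nu$, such that
\begin{equation}\label{eq:standing}
r,k,E\to\infty,\qquad\text{and}\qquad E\geq N^{\epsilon}\text{ whenever }p<N^{\epsilon}.
\end{equation}
Fix a non-principal ultrafilter on the indices. Statements are understood to hold for a set of $\nu$ in this ultrafilter, and limits are taken along it. Implied constants may depend on the sequence but not on $\nu$. For $z\in F$ and $h\in\Z$ we write
$$z_h=z^{p^h}$$
when $z$ is one of the coordinates $x,y,a,b$. The \emph{dual} of a statement is obtained by exchanging points and lines through $(x,y,a,b)\mapsto(a,-b,x,-y)$, which also exchanges $r$ and $k$.

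Let $\eta=(\epsilon/16)^2$, and let $M$ be the least power of $p$ with $M\geq N^{\eta}$. We say that the characteristic is \emph{large} if $p\geq N^{\eta}$, in which case $M=p$. Otherwise it is \emph{small}, and then $M<N^{2\eta}$ and $E\geq N^{\epsilon}$. Put
$$t=\lceil2+2/\eta\rceil,\qquad C_1=4t^2,\qquad C_2=200(2C_1)^{2t}.$$
The \emph{line blocks} and the \emph{point blocks} are, respectively, the nonempty real intervals of the form
\begin{align*}
&[u,\min\{uM/C_1,\ C_2r/E\}], && u=1,M,M^2,\dots,\\
&[u,\min\{uM/C_1,\ C_2\Delta\}], && u=Q,QM,QM^2,\dots.
\end{align*}
There are at most $t$ blocks in all. Every point block lies above every line block by a factor $\Omega(E)$.

\begin{definition}
A \textbf{frame} is a set $Z^*=S^*\cup T^*$ of integers $h$ for which the powers $p^h$ lie in distinct blocks, these being line blocks for $h\in S^*$ and point blocks for $h\in T^*$. We write $p^hD_h$ for the right endpoint of the block of $p^h$, so that $1\leq D_h\leq M/C_1$.

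A polynomial \textbf{fits} the frame if its variables are pairs $(A_i,B_i)$ for $i\in S^*$ and $(X_j,Y_j)$ for $j\in T^*$, and its degree in the pair indexed by $h$ is at most $D_h$. We evaluate it at an incidence by substituting $(a_i,b_i)$ and $(x_j,y_j)$.
\end{definition}

If a set $\cX$ of incidences involves exactly $m'$ points and $n'$ lines, put $\|\cX\|=rm'+kn'$. Call $\cX$ \emph{$\delta$-dense} if $|\cX|>\delta\|\cX\|$.

\begin{proposition}\label{theorem:refine}
There exist a nonempty frame, a polynomial $H$ that fits it, and a $\frac1{10}$-dense set $\cX$ of incidences with the following property. At every incidence in $\cX$ the polynomial $H$ vanishes, and its gradient in each pair of variables is nonzero.
\end{proposition}

\subsection{Lemmata}

Say that a polynomial $f$ in the variables $(X_j)_{j\in T^*}$ has \emph{level $\kappa$} if its degree in each $X_j$ is at most $\kappa D_j$. Let $\tilde f(X)$ be the result of substituting $X_j=X^{p^j}$. This is a polynomial in $X^Q$, of degree $O(\kappa\Delta)$ in $X$. Since $\Delta/Q\leq20k/E$,
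\begin{equation}\label{eq:roots}
\text{either }\tilde f=0\text{ or }\tilde f\text{ has }O(\kappa k/E)\text{ distinct roots.}
\end{equation}
The dual holds for polynomials in $(A_i)_{i\in S^*}$, where $\tilde f$ has degree $O(\kappa r/E)$. In particular there is $\theta=O(1/E)$ such that a fitting polynomial vanishes either at all incidences on a given line or at no more than $\theta k$ of them. The same is true for a given point, with $\theta r$.

\begin{lemma}\label{theorem:split}
Suppose that $\cX$ is $\delta$-dense and that a fitting polynomial $G$ does not vanish on any $\delta$-dense subset of $\cX$. Then the set $\cX_1$ of incidences in $\cX$ at which $G\neq0$ is $(\delta-\theta)$-dense.
\end{lemma}

\begin{proof}
Let $\cX_0$ consist of the incidences in $\cX$ that share neither a point nor a line with a member of $\cX_1$. Then $G$ vanishes on $\cX_0$, so $|\cX_0|\leq\delta\|\cX_0\|$. The result follows from
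$$\delta\|\cX_0\|+\delta\|\cX_1\|\leq\delta\|\cX\|<|\cX|\leq|\cX_0|+|\cX_1|+\theta\|\cX_1\|.$$
\end{proof}

\begin{lemma}\label{theorem:cut}
For the frame given by the left endpoints of all the blocks, some nonzero fitting polynomial vanishes on a $\frac19$-dense set.
\end{lemma}

\begin{proof}
Let $V$ be the space of polynomials of degree at most $C_2\Delta/(2Q)$ in each of $X,Y$ and at most $C_2r/(2E)$ in each of $A,B$. The multiples of $H_0$ in $V$ have codimension at most $(160/C_2)\dim V$.

Consider the monomials in $V$ whose four exponents have all their base $M$ digits at most $M/(2C_1)$. There are at least $(2C_1)^{-2t}\dim V$ of them, because dividing every digit by $2C_1$ and rounding down is a map with fibres of size at most $(2C_1)^{2t}$. So some nonzero combination of them is a multiple of $H_0$. Introducing a separate variable for each digit turns it into a fitting polynomial. This vanishes on a set $\cX$ with $|\cX|\geq I/4$ and $\|\cX\|\leq2I$.
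\end{proof}

\subsection{Proof of Proposition \ref{theorem:refine}}

Define the size of a frame to be $\sum_h(1+\lfloor\log_pD_h\rfloor)$. The size $J_0$ of the frame in Lemma \ref{theorem:cut} is $O(1)$ in large characteristic and $O(\log N)$ in small characteristic, so $J_0\theta=o(1)$. Put $\delta_J=\frac19-(J_0-J)t\theta$. Choose a frame of least size $J$ for which some nonzero fitting polynomial vanishes on a $\delta_J$-dense set $\cX$. The frame is nonempty, since that polynomial is not constant.

We treat the elements $h$ of the frame in turn, each time shrinking $\cX$ and lowering its density parameter $\delta$ by $\theta$. Throughout we have $\delta\geq\delta_{J-1}>\frac1{10}$. Given $h$, let $H_h$ have least total degree among the nonzero fitting polynomials that vanish on a $\delta$-dense subset of $\cX$, and replace $\cX$ by that subset.

Suppose that both partial derivatives of $H_h$ in the pair indexed by $h$ were identically zero. Then $H_h$ would involve only $p$th powers of those two variables. We could replace $h$ by $h+1$, or delete it if $D_h<p$, contradicting the choice of $J$. So one of the derivatives is a nonzero fitting polynomial of smaller degree. By Lemma \ref{theorem:split} it is nonzero throughout a $(\delta-\theta)$-dense subset, which becomes the new $\cX$.

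At the end every $H_h$ vanishes on $\cX$. Since $F$ is infinite, a suitable linear combination $H$ of the $H_h$ has all the required gradients nonzero. \qed

\section{Interpretation as linear algebra}\label{section:linear}

The polynomial $H$ may still have large degree. In this section we use it to obtain relations of bounded degree, which are conveniently stated in a limiting field.

Form the disjoint union, over all $\nu$, of the sets $\cX$ from Proposition \ref{theorem:refine}. Call a subset \emph{negligible} if its relative size in $\cX$ tends to zero. The negligible sets form a proper ideal, so there is an ultrafilter on the union that contains none of them. The words \emph{almost every incidence} refer to this ultrafilter. As $\cX$ is $\frac1{10}$-dense, a set with $o(k)$ incidences on each line, or with $o(r)$ at each point, is negligible.

Let $\bF$ be the field of $F$-valued functions of an incidence, modulo equality almost everywhere. Let $\bP$ and $\bL$ be the subfields represented by functions that depend, for each $\nu$, only on the point and only on the line. They are infinite and perfect, and $x,y\in\bP$ and $a,b\in\bL$. Let ${}^*\Z$ be the ordered group of integer sequences modulo the ultrafilter on $\nu$. Each $h\in{}^*\Z$ gives an automorphism $z\mapsto z^{p^h}$ of $\bF$, of $\bP$ and of $\bL$. We regard the frame as a finite subset of ${}^*\Z$.

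A \emph{multilinear fraction} is a ratio of two polynomials of degree at most one in each variable. A subspace is \emph{defined over $\bP$} if it has a basis with entries in $\bP$.

\begin{proposition}\label{theorem:linear}
There are disjoint nonempty finite sets $S,T\subseteq{}^*\Z$, with union $Z$, that have the following properties.
\begin{enumerate}
\item For distinct $h,h'\in Z$ we have $N^{\eta}\leq p^{|h-h'|}\ll\Delta$.
\item The $(x_j)_{j\in T}$ are algebraically independent over $\bL$, and each $x_i$ with $i\in S$ is a multilinear fraction in them over $\bL$. The $(a_i)_{i\in S}$ are algebraically independent over $\bP$, and each $a_j$ with $j\in T$ is a multilinear fraction in them over $\bP$.
\item There are nonzero $c_h\in\bF$ such that
$$c_i\frac{\partial x_i}{\partial x_j}+c_j\frac{\partial a_j}{\partial a_i}=0\qquad(i\in S,\ j\in T).$$
The graph on $Z$ that joins $i$ to $j$ when these derivatives are nonzero is connected.
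\item Let $\cA,\cB\subseteq\bF^Z$ be spanned by the vectors $(\partial x_h/\partial x_j)_h$ for $j\in T$ and $(\partial a_h/\partial a_i)_h$ for $i\in S$, respectively. There is a subspace $W\subseteq(\bF^2)^Z$, defined over $\bP$, that projects onto each factor $\bF^2$ and is orthogonal to $(\xi_h(1,a_h))_h$ for every $\xi\in\cA$. The dual statement holds for $\cB$ and $\bL$.
\end{enumerate}
\end{proposition}

\subsection{Lemmata}

\begin{lemma}\label{theorem:independent}
Let $h_1<\dots<h_c$ in ${}^*\Z$ satisfy $p^{h_{i+1}-h_i}\to\infty$ and $p^{h_c-h_1}=o(k)$. Then the $x_{h_i}$ are algebraically independent over $\bL$. The dual also holds.
\end{lemma}

\begin{proof}
A nonzero relation has bounded degree, so it becomes a nonzero polynomial in $x_{h_1}$ of degree $o(k)$ whose coefficients depend only on the line. It can hold only on a negligible set.
\end{proof}

We also need to differentiate relations of unbounded degree. The \emph{gap} at $j\in T^*$ is $p^{j-j'}$, where $j'$ is the preceding element of $T^*$. It is infinite if there is no such element. Gaps in $S^*$ are defined in the same way.

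In small characteristic the product of all the finite gaps is at most $N^2\leq M^{2/\eta}$. So there is an integer $1\leq u\leq2/\sqrt{\eta}$ such that no gap lies in $(\Gamma,\Gamma M^2]$, where $\Gamma=M^{2u}$. Note that $\Gamma\leq N^{8\sqrt\eta}\leq E^{1/2}$. We call $h$ a \emph{leader} if its gap exceeds $\Gamma$, and we put $\kappa=\Gamma+1$. In large characteristic we call every element of the frame a leader, and we put $\kappa=2t+1$. In both cases $\kappa=o(E)$.

\begin{lemma}\label{theorem:generic}
Attach to each line a family of polynomials in $(X_j)_{j\in T^*}$ of level $\kappa$. Suppose that at almost every incidence all the polynomials attached to its line vanish at $(x_j)_{j\in T^*}$. Then at almost every incidence:
\begin{enumerate}
\item Those of level $2t+1$ are identically zero.
\item For each leader $j\in T^*$, all their derivatives $\partial/\partial X_j$ vanish there too.
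\end{enumerate}
The dual also holds.
\end{lemma}

\begin{proof}
By (\ref{eq:roots}), outside a negligible set we have $\tilde f=0$ for every attached $f$. Let $\prod_hX_h^{e_h}$ be a monomial of $f$, and let $j'$ precede $j$ in $T^*$.

If $f$ has level $2t+1$ then $\sum_{h<j}e_hp^h\leq t(2t+1)p^j/C_1<p^j$ for every $j$. So distinct monomials remain distinct in $\tilde f$, and $f=0$. This proves the first claim, and also the second in large characteristic.

In small characteristic, if $j$ is a leader then $\sum_{h<j}e_hp^h\leq t\kappa Mp^{j'}/C_1<p^j$. So $e_j$ is congruent modulo $p$ to the digit of $p^j$ in the base $p$ expansion of $\sum_he_hp^h$. The image of $X_j\,\partial f/\partial X_j$ under our substitution is therefore obtained from $\tilde f$ by multiplying each monomial by that digit of its exponent. Hence it is zero, and so is the image of $\partial f/\partial X_j$.
\end{proof}

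\subsection{Proof of Proposition \ref{theorem:linear}}

In the first three steps we work over $F$, at almost every incidence. \emph{Restriction to the line} means the substitution $A_i=a_i$, $B_i=b_i$, $Y_h=a_hX_h+b_h$.

\medskip\noindent\emph{Step 1: the gradient of $H$.} Introduce variables $(X_h,Y_h)$ for all $h\in Z^*$, and let $G(X,Y;A)$ be obtained from $H$ by putting $B_i=Y_i-A_iX_i$. By Lemma \ref{theorem:generic} the restriction of $H$ to the line is identically zero. By its dual, $G(x,y;A)$ is identically zero in $A$. Differentiating these identities shows that at the incidence
$$\frac{\partial H}{\partial X_j}=-a_j\frac{\partial H}{\partial Y_j},\qquad \frac{\partial H}{\partial A_i}=x_i\frac{\partial H}{\partial B_i}.$$
By Proposition \ref{theorem:refine}, $\partial H/\partial Y_j$ and $\partial H/\partial B_i$ are nonzero there.

Let $R_i$ be the ratio of the restrictions of $\partial H/\partial A_i$ and $\partial H/\partial B_i$ to the line. It is a ratio of two polynomials of level $1$ that depend only on the line, and $x_i=R_i((x_j)_{j\in T^*})$. As $x_i\notin\bL$, and dually $a_j\notin\bP$, both $S^*$ and $T^*$ are nonempty. For $j\in T^*$ put $R_j=X_j$. For each leader $j\in T^*$ define
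$$\xi^j_h=\frac{\partial R_h}{\partial X_j}(x),\qquad v^j=\left(\xi^j_h(1,a_h)\right)_{h\in Z^*}.$$

\medskip\noindent\emph{Step 2: the space $W$.} Let $\Theta(A)$ be the gradient of $G$ in the variables $(X_h,Y_h)_{h\in Z^*}$, evaluated at $(x_h,y_h)$. This is a polynomial in $A$ with coefficients in $(F^2)^{Z^*}$. Let $W$ be the span of those coefficients. It depends only on the point. By Step 1 it contains the vector $\Theta(a)$, whose $h$th component is a nonzero multiple of $(-a_h,1)$ for every $h$. We claim that $W$ is orthogonal to each $v^j$.

For a multi-index $\mu$, let $G_{\mu}$ and $\Theta_{\mu}$ be the coefficients of $U^{\mu}$ in $G(X,Y;A+U)$ and $\Theta(A+U)$. Replacing $A_i$ by $A_i+U_i$ changes the arguments $(A_i,B_i)$ of $H$ to $(A_i+U_i,B_i-U_iX_i)$. So the restriction of $G_{\mu}$ to the line has degree at most $D_j$ in $X_j$ for $j\in T^*$, and at most $\mu_i$ in $X_i$ for $i\in S^*$. Substitute $X_i=R_i$ and clear denominators. The result has level $|\mu|+1$, depends only on the line, and vanishes at the incidence. Lemma \ref{theorem:generic} and the chain rule give
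$$\Theta_{\mu}(a)\cdot v^j=0\qquad(|\mu|\leq\kappa-1).$$
It remains to check that these $\Theta_{\mu}(a)$ span $W$. In small characteristic this is clear, since $\deg\Theta\leq tM\leq\kappa-1$.

In large characteristic consider the span over $F(A)$ of the partial derivatives of $\Theta$ of order at most $u$. It grows strictly with $u$ until it becomes constant, and its dimension is at most $2t$. So for $u=2t$ it contains every derivative. As $\Theta$ has degree less than $p$ in each variable, Taylor's formula shows that it contains $W$. Hence the matrix $(\Theta_{\mu})_{|\mu|\leq2t}$ has a nonzero minor of size $\dim W$. This minor has level $2t$ and depends only on the point. By the dual of Lemma \ref{theorem:generic} it does not vanish at $(a_i)_{i\in S^*}$. This proves the claim.

\medskip\noindent\emph{Step 3: discarding non-leaders.} Suppose that $i\in S^*$ is not a leader, and let $i'$ precede it. Then $x_i=x_{i'}^g$, where $g=p^{i-i'}\leq\Gamma$. The numerator of $R_i-R_{i'}^g$ has level $\kappa$, and $p$ divides $g$. So Lemma \ref{theorem:generic} gives $\xi^j_i=0$. Thus every $v^j$ is supported on the leaders.

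Let $S$ and $T$ be the sets of leaders in $S^*$ and $T^*$, and replace $W$ by its projection to the coordinates in $Z=S\cup T$. It is still orthogonal to the $v^j$. Property 1 holds by construction, and the independence statements in property 2 follow from Lemma \ref{theorem:independent}.

\medskip\noindent\emph{Step 4: bounding the degrees.} We now pass to $\bF$, where $W$ becomes a subspace defined over $\bP$. Its projection to the $h$th factor is defined over $\bP$ and contains $(-a_h,1)$. Since $a_h\notin\bP$, this projection is all of $\bF^2$.

Let $W_0$ consist of the $\omega\in W$ with $\omega_i\cdot(1,a_i)=0$ for all $i\in S$. Orthogonality to $v^j$ shows that such an $\omega$ also has $\omega_j\cdot(1,a_j)=0$ for all $j\in T$. Fix a basis of $W$ over $\bP$. The $i$th equation defining $W_0$ has degree one in $a_i$ and involves no other slope. So by Cramer's rule $W_0$ is spanned by vectors whose coordinates are multilinear polynomials in $(a_i)_{i\in S}$ over $\bP$. By Step 2 some member of $W_0$ has no zero component. Hence a suitable $\bP$-linear combination of the spanning vectors has the form
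$$\omega=\left(c_h(-a_h,1)\right)_{h\in Z},\qquad c_h\neq0.$$
Both $c_j$ and $c_ja_j$ are multilinear, so $a_j$ is a multilinear fraction. Also $\partial\omega/\partial a_i\in W$, because $W$ is defined over $\bP$. Its product with $v^j$ gives
$$c_i\xi^j_i+c_j\frac{\partial a_j}{\partial a_i}=0.$$

The dual of the argument so far expresses each $x_i$ as a multilinear fraction $R_i'$ in $(x_j)_{j\in T}$ over $\bL$. Lemma \ref{theorem:generic}, applied to the numerator of $R_i-R_i'$, shows that $\xi^j_i=\partial x_i/\partial x_j$.

We now have everything except connectedness. A multilinear fraction whose derivative in some variable is zero does not depend on that variable. It follows that the graph has no isolated vertex, since $x_i\notin\bL$ and $a_j\notin\bP$. It also follows that the other properties persist when we replace $Z$ by a connected component and project $W$ and its dual accordingly. \qed

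\section{Establishing periodicity}\label{section:period}

This section shows that the set $Z$ of Proposition \ref{theorem:linear} lies in an arithmetic progression, and relates the length of the progression to two transcendence degrees. By applying an automorphism we may assume that $\min Z=0$. Write $\ell=\max Z$, so that $p^{\ell}\ll\Delta\leq N$.

\begin{proposition}\label{theorem:period}
There exist a positive $e\in{}^*\Z$ and a positive integer $\gamma$ such that $\ell=\gamma e$ and $Z\subseteq\{0,e,\dots,\gamma e\}$. Moreover the numbers
$$\alpha=\trdeg_{\bL}\bL(x_{ue}:u\in\Z),\qquad\beta=\trdeg_{\bP}\bP(a_{ue}:u\in\Z)$$
are positive and satisfy $\alpha+\beta\leq\gamma+1$.
\end{proposition}

\subsection{Lemmata}

For $U\subseteq Z$ let $\cA_U$ and $\cB_U$ be the projections of $\cA$ and $\cB$ to $\bF^U$. We have $\dim\cA_U\geq|U\cap T|$ and $\dim\cB_U\geq|U\cap S|$, and any edge of the graph that leaves $U$ makes one of these inequalities strict. By connectedness,
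\begin{equation}\label{eq:connected}
\dim\cA_U+\dim\cB_U\geq|U|+1\qquad(\emptyset\neq U\subsetneq Z).
\end{equation}

Let $\mathbb{G}$ be the ordered group ${}^*\Z/\Z$ if $p$ is bounded, and ${}^*\Z$ otherwise. Distinct elements $h,h'$ of $\mathbb{G}$ satisfy $p^{|h-h'|}\to\infty$. The set $Z$ embeds in $\mathbb{G}$, and we write $\langle Z\rangle$ for the subgroup it generates. For finite $U\subseteq\mathbb{G}$ put
$$\rho(U)=\trdeg_{\bL}\bL(x_h:h\in U)+\trdeg_{\bP}\bP(a_h:h\in U).$$
This does not depend on the choice of representatives. It is monotone, submodular and translation invariant. We have $\rho(Z)=|Z|$. By (\ref{eq:connected}) and the Jacobian criterion, $\rho(U)\geq|U|+1$ for $\emptyset\neq U\subsetneq Z$.

\begin{lemma}\label{theorem:upper}
Every finite set of nonnegative elements of $\langle Z\rangle$ is contained in another such set $U$ with $\rho(U)\leq|U\cap[0,\ell)|+1$.
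\end{lemma}

\begin{proof}
Call $v,v'$ adjacent if $Z+v$ meets $Z+v'$. Any nonnegative element of $\langle Z\rangle$ can be reached from $0$ through nonnegative elements, by first adding and then subtracting members of $Z$. So we can enlarge the given set to a connected finite set $V$ of nonnegative elements. Enlarge $V$ again so that it contains $v+h-\ell$ whenever $v\in V$, $h\in Z$ and $v+h\geq\ell$. It remains connected. It remains finite because $v=O(\log_pN)$, while $\ell-h\geq\eta\log_pN$ for $h\neq\ell$. Put $U=V+Z$. The elements of $U$ that are at least $\ell$ form the set $V+\ell$, so $|U|-|V|=|U\cap[0,\ell)|$.

Build $U$ by adding the translates $Z+v$ in increasing order of $v$, and group the translates added so far into connected components. Suppose that the new translate $Z'$ meets components with unions $U_1,\dots,U_c$, where $c\geq0$. The largest element of $Z'$ is new, so each $Z'\cap U_i$ is a nonempty proper subset of $Z'$. Submodularity gives
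$$\rho(Z'\cup U_1\cup\dots\cup U_c)\leq|Z'|+\sum_{i=1}^c\left(\rho(U_i)-|Z'\cap U_i|-1\right).$$
So the sum of $\rho-1$ over all components increases by at most the number of new elements minus one. At the end there is a single component, and $\rho(U)-1\leq|U|-|V|$.
\end{proof}

\begin{lemma}\label{theorem:lower}
Suppose that the characteristic is small and that $p^g\ll N^{\eta}\Delta$. Then $\rho(U)\geq|U|$ for every finite subset $U$ of the interval $[0,g]$ in $\mathbb{G}$.
\end{lemma}

\begin{proof}
Choose representatives, and apply Lemma \ref{theorem:independent} to those $h\in U$ with $p^h\leq k/N^{\eta}$. The remaining powers $p^h$ lie within a factor $O(N^{2\eta}r/E)=o(r)$ of one another, so the dual of the lemma applies to them.
\end{proof}

\subsection{Proof of Proposition \ref{theorem:period}}

No positive $g\in\langle Z\rangle$ has $p^g<N^{\eta}$. In large characteristic this is trivial. In small characteristic, Lemma \ref{theorem:upper} applied to $\{\ell,\ell+g\}$ would give a set $U$ with $\rho(U)<|U\cap[0,\ell+g]|$, contrary to Lemma \ref{theorem:lower}. So $g\mapsto\lim g/\log_pN$ embeds $\langle Z\rangle$ as a discrete subgroup of $\mathbb{R}$, and $\langle Z\rangle$ is cyclic.

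Let $e\in{}^*\Z$ represent its positive generator, with $\ell=\gamma e$ in $\mathbb{G}$. Lemma \ref{theorem:independent} gives $\alpha,\beta\geq1$, and Lemma \ref{theorem:upper} gives $\alpha+\beta\leq\gamma+1$. If $p$ is unbounded then the proof is complete.

Suppose from now on that $p$ is bounded, and hence constant. Lemma \ref{theorem:lower} applied to $\{0,e,\dots,\gamma e\}$ gives
\begin{equation}\label{eq:tight}
\alpha+\beta=\gamma+1.
\end{equation}
Write each $h\in Z$ as $\bar he+w_h$, with ordinary integers $0\leq\bar h\leq\gamma$ and $w_h$. The $\bar h$ are distinct and have no common factor. If the points $(\bar h,w_h)$, which include the origin, are collinear, then $w_h=\lambda\bar h$ for an integer $\lambda$. We then finish by replacing $e$ with $e+\lambda$. We assume that they are not collinear, and use their Newton polygon to contradict (\ref{eq:tight}).

\medskip\noindent\emph{Step 1: sharing out the edges.} For real $\lambda$ let $Z_{\lambda}$ be the set of $h$ that minimise $w_h+\lambda\bar h$. It is a proper subset of $Z$. Define the width of a nonempty subset of $Z$ to be $\max\bar h-\min\bar h$. Call $\lambda$ \emph{critical} if $Z_{\lambda}$ has positive width. There are finitely many critical values, they are rational, and the corresponding widths sum to $\gamma$.

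Let $c=\dim\cA_{Z_{\lambda}}$. Some nonzero vector in $\cA_{Z_{\lambda}}$ vanishes on the first $c-1$ elements of $Z_{\lambda}$. By (\ref{eq:connected}), some nonzero vector in $\cB_{Z_{\lambda}}$ is supported on the first $c$. So there are $\zeta^{\lambda}\in\cB$ and $\xi^{\lambda}\in\cA$ whose supports meet $Z_{\lambda}$ in nonempty sets, of widths $\alpha_{\lambda}$ and $\beta_{\lambda}$ respectively, with
$$\sum_{\lambda}(\alpha_{\lambda}+\beta_{\lambda})\leq\gamma.$$
We will show that $\alpha\leq\sum\alpha_{\lambda}$. Dually $\beta\leq\sum\beta_{\lambda}$, and this contradicts (\ref{eq:tight}).

\medskip\noindent\emph{Step 2: a concave weight.} Let $R$ be a large integer with $\lambda R\in\Z$ for all critical $\lambda$. Put $\varphi(u)=-(u-\frac14)^2/(2R)$, so that $\varphi'=\lambda$ at $u_{\lambda}=\frac14-\lambda R$. For $v\in\Z$ and $h\in Z$ put $\psi_v(h)=w_h+\varphi(v+\bar h)$. Call an integer $u$ \emph{dominant} if we can write $u=v+\bar h_0$ and find $\zeta\in\cB$ such that
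\begin{equation}\label{eq:dominant}
\begin{gathered}
h_0\text{ is the unique minimiser of }\psi_v\text{ on the support of }\zeta,\\
\psi_v(h_0)<\min_Z\psi_v+\log_p2.
\end{gathered}
\end{equation}
We claim that all but at most $\sum\alpha_{\lambda}$ integers are dominant.

Suppose first that $|u-u_{\lambda}|>\gamma$ for every critical $\lambda$. Then $Z_{\lambda}$ is one fixed singleton $\{h_0\}$ as $\lambda$ runs over the values of $\varphi'$ on $[u-\gamma,u+\gamma]$. By the mean value theorem $h_0$ is the unique minimiser of $\psi_{u-\bar h_0}$ on all of $Z$. So $u$ is dominant, with $\zeta=\zeta^{\lambda}$ for any such $\lambda$. Note that $h_0=0$ when $u$ is large and negative, and $h_0=\ell$ when $u$ is large and positive.

Suppose next that $|u-u_{\lambda}|\leq\gamma$ with $\lambda$ critical. Up to a term independent of $h$,
$$\psi_v(h)=w_h+\lambda\bar h-\frac{(v+\bar h-u_{\lambda})^2}{2R}.$$
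For the relevant $v$ the fraction is at most $2\gamma^2/R$. So for large $R$ the values of $\psi_v$ on $Z_{\lambda}$ are smaller than all its other values, and exceed the minimum by less than $\log_p2$. Within $Z_{\lambda}$, the value decreases as $v+\bar h$ moves away from $u_{\lambda}$. If $u>u_{\lambda}+\alpha_{\lambda}/2$ then (\ref{eq:dominant}) holds with $\zeta=\zeta^{\lambda}$ and $h_0$ the last element of its support in $Z_{\lambda}$. If $u<u_{\lambda}-\alpha_{\lambda}/2$ then we use the first element. As $u_{\lambda}\in\Z+\frac14$, only $\alpha_{\lambda}$ integers remain. This proves the claim.

\medskip\noindent\emph{Step 3: bounding $\alpha$.} Let $J$ be a long interval of integers centred at $0$. By the note in Step 2, for every dominant $u\in J$ we can take $[v,v+\gamma]\cap\Z\subseteq J$. It suffices to show that the tuple $(x_{ue})_{u\in J}$ is algebraic over the field generated over $\bL$ by its non-dominant coordinates.

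If it is not, then its locus over that field has positive dimension, and so contains a curve through the tuple over the algebraic closure $\overline{\bF}$. A branch of this curve gives power series $s_u\in\tau\overline{\bF}[[\tau]]$, not all zero, with two properties. First, $s_u=0$ for non-dominant $u$. Second, $(x_{ue}+s_u)_{u\in J}$ satisfies every polynomial relation over $\bL$ that $(x_{ue})_{u\in J}$ does.

Choose $u$ to minimise $\log_p(\ord s_u)-\varphi(u)$. Then $u$ is dominant. Take $v,h_0,\zeta$ as in (\ref{eq:dominant}), and put $w=\min_hw_h$. The element $x_{h+ve-w}$ is perturbed by
$$\delta_h=s_{v+\bar h}^{\,p^{w_h-w}}.$$
By the choice of $u$ there is $C>0$ with $\ord\delta_h\geq Cp^{\psi_v(h)}$ for all $h$, and with equality for $h=h_0$.

Let $\phi$ be the automorphism corresponding to $ve-w$. Apply it to the fractions in Proposition \ref{theorem:linear} and expand to first order. This shows that $(\delta_h)$ lies in the span of $\phi(\cA)$, up to terms of order at least $2\min_h\ord\delta_h$. Property 3 of that proposition says that $\sum_hc_h\zeta_h\xi_h=0$ for all $\xi\in\cA$. Therefore
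$$\ord\sum_h\phi(c_h\zeta_h)\delta_h\geq2Cp^{\min_Z\psi_v}.$$
But by (\ref{eq:dominant}) the left side equals $Cp^{\psi_v(h_0)}$, which is smaller. This contradiction completes the proof. \qed

\section{Locating the subfield}\label{section:subfield}

So far we have not used any information about which finite fields lie in $F$. Let $e,\alpha,\beta$ be as in Proposition \ref{theorem:period}, and let $\sigma$ be the automorphism $z\mapsto z^{p^e}$. Its fixed field in $F$ is finite, of some order $q\leq p^e$. We show that $q$ controls both average degrees.

\begin{proposition}\label{theorem:subfield}
We have $r\ll q^{\beta}$ and $k\ll q^{\alpha}$.
\end{proposition}

\begin{proof}
By duality it suffices to bound $r$. The idea is that each point has a finite-dimensional tangent space on which $\sigma$ acts, and that the lines through the point give distinct invariant subspaces.

Let $\cT$ be the space of sequences $(\delta_g)_{g\in e\Z}$ in $\bF^2$ such that $(\delta_{ue+h})_{h\in Z}$ is orthogonal to $\sigma^u(W)$ for every $u\in\Z$. Since $W$ projects onto the factors indexed by $0$ and $\ell$, such a sequence is determined by $\gamma$ consecutive terms. So $\cT$ is finite-dimensional, and it is defined over $\bP$. The formula $(\Phi\delta)_g=\sigma(\delta_{g-e})$ defines a $\sigma$-semilinear bijection of $\cT$. It maps the subspace
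$$\cT'=\{\delta\in\cT:\delta_g\text{ is a multiple of }(1,a_g)\text{ for all }g\}$$
onto itself.

We check that $\cT'\neq0$. Each $x_h$ with $h\in Z$ is a rational function over $\bL$ of the others. For $h\in S$ this is given, and for $h\in T$ we invert the fractional linear dependence of a neighbouring $x_i$ on $x_h$. Taking $h=0$ and $h=\ell$ shows that $\bL(x_g:g\in e\Z)$ is finitely generated over $\bL$. It is not algebraic, so it has a nonzero derivation $\partial$ over $\bL$. By the chain rule $(\partial x_{ue+h})_{h\in Z}\in\sigma^u(\cA)$ for all $u$. Hence $((\partial x_g)(1,a_g))_g$ is a nonzero member of $\cT'$. Applying a power of $\Phi$ gives a member with $\delta_0\neq0$.

Fix a basis of $\cT$ over $\bP$, and let $\pi$ be the vector of Pl\"ucker coordinates of $\cT'$. The ratios of its entries generate over $\bP$ the smallest extension $\bP'$ over which $\cT'$ is defined. By the last paragraph and the definition of $\cT'$,
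$$a\in\bP'\subseteq\bP(a_g:g\in e\Z).$$
So $\trdeg_{\bP}\bP'\leq\beta$. Invariance under $\Phi$ says that $\Xi\sigma(\pi)$ is a scalar multiple of $\pi$, for some invertible matrix $\Xi$ over $\bP$.

Now choose representatives, and restrict to the incidences at which $\Xi$ is invertible, $\pi\neq0$ and this proportionality holds. For each point, consider the values of $\pi$ at its incidences, and select from them a basis $\pi^1,\dots,\pi^c$ of their span. Then $\Xi\sigma(\pi^i)=\lambda_i\pi^i$ with $\lambda_i\neq0$, and $\pi^i$ and $\lambda_i$ depend only on the point. After reordering and rescaling, at almost every incidence $c$ is constant and $\pi=\sum_iz_i\pi^i$ with $z_1=1$. Comparing coefficients gives
$$\lambda_i\sigma(z_i)=\lambda_1z_i.$$
The ratio of two nonzero solutions of this equation is fixed by $\sigma$. So for a given point each $z_i$ takes at most $q$ values in $F$.

We have $\bP'=\bP(z_1,\dots,z_c)$. So $a$ is a root of a monic polynomial whose coefficients are rational functions over $\bP$ of at most $\beta$ of the $z_i$. Hence there is a non-negligible set of incidences in which each point has only $O(q^{\beta})$ slopes. The set $\cX$ involves at most $10|\cX|/r$ points, and so $r\ll q^{\beta}$.
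\end{proof}

\section{Proving Theorems \ref{theorem:incidences} and \ref{theorem:beck}}\label{section:proofs}

\subsection{Proof of Theorem \ref{theorem:incidences}}

\emph{The upper bound.} We may assume that $\epsilon\leq1$. If the bound fails then there is a sequence of configurations for which $I$ is at least $\nu$ times the claimed bound, with the factor $N^{\epsilon}$ omitted when $p\geq N^{\epsilon}$. This sequence satisfies (\ref{eq:standing}), and $I/\Sigma_F(m,n)\to\infty$. Propositions \ref{theorem:period} and \ref{theorem:subfield} give a subfield of order $q$ and positive integers $\alpha,\beta$ with
$$\frac Im\ll q^{\beta},\qquad\frac In\ll q^{\alpha},\qquad q^{\alpha+\beta-1}\leq p^{\gamma e}\ll\frac{mn}{I}.$$
So $I\ll\Sigma_F(m,n)$ along the ultrafilter, which is a contradiction.

\medskip\noindent\emph{The lower bound.} We adapt Elekes's grid \cite{elekes}; see \cite{lewko,yu} for examples over prime and algebraically closed fields. For finite $A,B,C\subseteq F$, the $|B||C|$ lines with slope in $B$ and intercept in $C$ have $|A||B||C|$ incidences with $A\times(AB+C)$. It is enough to use $O(m)$ points and $O(n)$ lines, since we may pass to random subsets or add further elements.

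Let $z$ generate the multiplicative group if $F$ is finite. Otherwise let $z$ have sufficiently large or infinite degree over $\mathbb{F}_p$. Given a subfield $\mathbb{F}_q$, let $V_i$ be the $\mathbb{F}_q$-span of $1,z,\dots,z^{i-1}$.

Consider the term of $\Sigma_F$ given by $q,\alpha,\beta$. Put $\gamma=\alpha+\beta-1$ and $c=\min\{m/q^{\alpha},n/q^{\beta}\}$. If $q^{\gamma}>|F|$ or $c>|F|$ then this term is at most $mn/|F|$. That is the term given by $q=|F|$ and $\alpha=\beta=1$, for which neither inequality holds. So we may assume that $q^{\gamma},c\leq|F|$. Take $A=V_{\alpha}$ and $B=V_{\beta}$.

If $c\geq q^{\gamma}$, let $C$ be a union of $\lfloor c/q^{\gamma}\rfloor$ cosets of $V_{\gamma}$. This gives $\Omega(\min\{q^{\beta}m,q^{\alpha}n\})$ incidences. If $c<q^{\gamma}$, let $C=V_{\gamma}$, and keep $m'=\min\{m,q^{\alpha+\gamma}\}$ random points and $n'=\min\{n,q^{\beta+\gamma}\}$ random lines. The expected number of incidences is $m'n'/q^{\gamma}$. Since $m'=m$ or $n'=n$, this is at least the term in question.

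In the given range $m+n\leq2(mn)^{2/3}$, so it remains to attain $(mn)^{2/3}$. Write $(m^2/n)^{1/3}=p^iu$ and $(n^2/m)^{1/3}=p^jv$, with integers $i,j\geq0$ and $1\leq u,v<p$. If $(mn)^{1/3}\geq|F|$ then $(mn)^{2/3}\leq mn/|F|$. If $uv\geq p$ then $(mn)^{2/3}$ is at most the term of $\Sigma_F$ given by $p,i+1,j+1$. In the remaining case take $q=p$, and put $V_i(u)=V_i+\{gz^i:g\in\Z,\ 0\leq g<u\}$. Let
$$A=V_i(u),\qquad B=V_j(v),\qquad C=V_{i+j}(uv).$$
Then $AB+C\subseteq V_{i+j}(2uv)$. We obtain $O(m)$ points, $O(n)$ lines and at least $(mn)^{2/3}$ incidences. \qed

\subsection{Proof of Theorem \ref{theorem:beck}}

Put $m=|P|$ and $K=q+m^{\epsilon}$. A subset $L$ of $L(P)$ has $n\leq m^2$ lines. So Theorem \ref{theorem:incidences} with $\epsilon/6$ in place of $\epsilon$, together with (\ref{eq:simple}), gives
$$I(P,L)\ll_{\epsilon}K^{1/3}(mn)^{2/3}+m+n.$$
It follows that, for $j$ larger than a constant depending on $\epsilon$, the number of lines with at least $j$ points of $P$ is $O_{\epsilon}(Km^2/j^3+m/j)$.

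Let $C$ be large in terms of $\epsilon$. Summing dyadically, the lines with between $CK$ and $m/C$ points contain $O_{\epsilon}(m^2/C)$ pairs of points, which is less than half of all pairs. If no line has more than $m/C$ points then at least half of the pairs lie on lines with fewer than $CK$ points. There must then be $\Omega_{\epsilon}(m^2/K^2)$ such lines. \qed

\end{document}
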